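\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{defn}[lemma]{Definition}
\newenvironment{pf}[1][Proof]{\par\medskip\noindent{\bf #1:} }{\hfill$\Box$\par\medskip}
\def\C{{\cal C}} \def\F{{\cal F}} \def\N{{\cal N}}
\def\Y{{\cal Y}} \def\U{{\cal U}} \def\OO{{\cal O}}
\def\M{\overline{\cal M}}
\def\CC{{\mathbb C}} \def\RR{{\mathbb R}} \def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}} \def\PP{{\mathbb P}}
\def\fa{{\mathfrak a}} \def\fb{{\mathfrak b}}
\def\eps{\varepsilon} \def\Th{{\rm th}}

\title{Virtual moduli cycles and Gromov--Witten\\
invariants under symplectic homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We first show that a homeomorphism which is locally a $C^0$-limit of symplectic embeddings transports regular solutions of the Cauchy--Riemann equation with local degree $+1$. We then prove that such a homeomorphism between closed symplectic manifolds preserves the virtual class in the space of stable maps, and hence the Gromov--Witten invariants of every genus.
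\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

This paper extends the invariance theorem of Li and Tian [LT]. To a closed symplectic manifold $(V,\omega)$ they attach a rational homology class $e_A(V,g,k)$ of the space $\overline\F_A(V,g,k)$ of continuous stable maps. They prove that it depends only on the deformation class of $\omega$ on the smooth manifold $V$. The space $\overline\F_A(V,g,k)$ depends only on the topology of $V$, so one may ask whether the class is also preserved by maps which are not smooth.

Call a homeomorphism $h:V\to V'$ {\em symplectic} if near each point it is a uniform limit of symplectic embeddings. These are the isomorphisms of $C^0$-symplectic geometry. Our main result, Theorem 2.4, is that
$$h_*\,e_A(V,g,k)=e_{h_*A}(V',g,k)$$
for all closed symplectic manifolds, all symplectic homeomorphisms, and all $A,g,k$. There is no positivity or rationality assumption, and no ambiguity of sign.

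If $h$ were a limit of globally defined symplectomorphisms, it would be homotopic to one, and there would be nothing to prove. Here the approximations are only local. On overlaps they are $C^0$-close, but their derivatives are unrelated.

The virtual class has been constructed in many ways ([LT], [FO], [Si], [Pa]), and its coefficients have been refined ([AMS1], [AMS2], [BX]). The invariance proved in these works is under diffeomorphisms and smooth deformations. On the $C^0$ side, symplectic homeomorphisms preserve coisotropic submanifolds whose images are smooth [HLS], but can shrink the area of a smooth symplectic disc [BO]. We know of no earlier publication on their effect on Gromov--Witten invariants. As the definition of $e_A$ we take the global Kuranishi charts of Abouzaid--McLean--Smith and Hirschi--Swaminathan ([AMS1], [AMS2], [HS]).

The idea is as follows. If $\varphi$ is a local approximation of $h$ and $J'$ is compatible with $\omega'$, then $\varphi^*J'$ is compatible with $\omega$. We cut the domain into pieces and use one such structure on each piece. The resulting equation still computes the class of $V$, while $h$ carries its solutions close, in measure, to $J'$-holomorphic maps. It remains to show that each $J'$-holomorphic map is obtained with multiplicity one. A rotation of $h\times h^{-1}$ shows that the multiplicity is $\pm1$. This classical device was used in $C^0$-symplectic topology in [BHS]. To exclude $-1$ we compute the framed bordism class (cf.\ [ET]) of a one-dimensional moduli space in two ways.

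Both $V$ and $V'$ are assumed smooth. We do not construct a virtual class on a topological symplectic manifold without a smooth symplectic structure.

\tableofcontents

\section{Euler classes for families of curves}

In this section we recall the virtual class and give a description of it adapted to weak convergence. Cohomology means \v Cech cohomology over $\QQ$, and homology classes are regarded as functionals on it. We write $\Th$ for a Thom class. Target manifolds are connected. We freely use monotonicity, removal of singularities, Gromov compactness, and the small energy estimates on discs and long cylinders [MS]. We also use Gromov's observation [Gr] that the graph of a solution of an inhomogeneous equation is pseudo-holomorphic.

Let $G$ be a compact connected Lie group and $\C\to P$ an equivariant family of marked nodal curves over an oriented $G$-manifold. An {\em equation} is a smooth invariant pair $(J,\nu)$ on $\C\times V$. Here $J$ is an $\omega$-compatible almost complex structure on $V$ and $\nu$ is a $TV$-valued $1$-form along the curves. Near the nodes, $J$ is required to be a fixed structure and $\nu=0$. A solution is a pair $(p,u)$, where $u:\C_p\to V$ has class $A$ and $\overline\partial_Ju=\nu^{0,1}$.

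Let $\kappa$ be a continuous equivariant section, over the space of solutions, of an oriented bundle pulled back from $P$. Let $Z$ be an open subset of $\kappa^{-1}(0)$ with finite stabilizers. Over a compact part of $Z$, choose a finite dimensional representation $W$ of inhomogeneous terms, supported away from the nodes, which spans all cokernels.

The gluing theorem says that the nearby solutions $(p,w,u)$ of $\overline\partial_Ju=(\nu+w)^{0,1}$ form a topological manifold $T$, locally a product over $P$, which is oriented once $W$ is ([Pa, Appendix B], [Sw], [HS]). The dependence of $J$ on the domain is removed by passing to graphs. We call $T$ a {\em thickening}. Extend $\kappa$ to $T$ and put
$$[Z](\alpha)=\langle\alpha\cup(w,\kappa)^*\Th,[T/G]\rangle,\qquad\alpha\in H^*_c(Z/G).$$
Taking direct sums shows that this is independent of $W$. It is compatible with restriction to open subsets, and the definition gives the following properties.

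\smallskip
\noindent(E1) Imposing a further equation $s=0$ amounts to multiplying by $s^*\Th$.

\noindent(E2) In a one-parameter family, the two ends of a compact open set of solutions give the same value on any cohomology class of its quotient by $G$.

\noindent(E3) For a fixed smooth curve, trivial $G$ and compact $Z$ of expected dimension zero, $[Z](1)$ is the signed count after a generic perturbation.
\smallskip

The global charts of [AMS2], [HS] are of this form, with $J$ fixed and $\nu=0$. Their base $B_1$ is an open set of stable maps $j_1$ to a projective space with $H^1(j_1^*\OO(1))=0$, and $G_1$ is the projective unitary group. Their zero set $Z_1$ consists of stable $J$-holomorphic maps together with a {\em framing} $j_1$. For each stable map, the section $\kappa_1$ cuts out transversally one free $G_1$-orbit of framings. The class $e_A(V,g,k)$ is the image of $[Z_1]$.

We need framings which depend only on the energy measure. Assume $k\ge1$ and $2g-2+k>0$, and put $a=\omega(A)\ge0$. Let $B\subset\M_{g,k}(\PP^N,N+g)$ be the set of $b=(C,x,j)$ with $H^1(j^*\OO(1))=0$, and let $G=PU(N+1)$. Then $B$ is an effective complex orbifold, smooth over the stack of nodal curves. To apply the construction above we pass to its unitary frame bundle and enlarge $G$, without changing notation.

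Let $\lambda$ be the measure on $C$ pulled back by stabilization from a K\"ahler form on $\M_{g,k+1}$, scaled to have mass $a_0\in[1,2]$. For a measure $\mu$ on $C$ put
$$m(b,\mu)=\int_C\Big(\Pi_{j(z)}-\frac1{N+1}\Big)\,d(\mu+\lambda),$$
where $\Pi_{j(z)}$ is the orthogonal projection onto the line $j(z)$. We call $\mu$ {\em balanced} if it is nonnegative, has mass at most $a+1$, and $m(b,\mu)=0$. This normalization comes from [BLY], [Do].

\begin{lemma}
Given $\eta>0$, one can choose $N$ and $a_0$ so that:

\noindent(1) the stable maps carrying a balanced measure form a compact subset $K$ of $B$;

\noindent(2) for any metric on $\C$ there is $r_0>0$ such that balanced measures give mass less than $\eta$ to all closed balls of radius $r_0$;

\noindent(3) if $u$ solves an equation with $\nu=0$ and $u^*\omega$ is balanced, then $(b,u)$ has finite stabilizer.

\noindent The same choice can be made for two targets with the same $a$.
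\end{lemma}

\begin{pf}
Take the trace of $m=0$ against the projection onto a subspace $S$. If $M\le a+3$ is the total mass, we get
\begin{equation}\tag{1.1}
(\mu+\lambda)(j^{-1}\PP(S))\le M\dim S/(N+1).
\end{equation}
The $\lambda$-mass of a subcurve is $a_0x$, where $x$ lies in a finite set independent of $N$, and $x>0$ if the subcurve has positive genus.

The balanced pairs $(b,\mu)$ form a weakly compact set. Suppose $H^1(L)\ne0$, where $L=j^*\OO(1)$. By duality there is a nonzero map $L\to\omega_C$. It embeds $L|_Y$ in $\omega_Y$, where $Y$ is its support. Thus $1\le h^0(L|_Y)\le h^0(\omega_Y)\le g$. So $Y$ has positive genus and $j(Y)$ spans a subspace of dimension at most $g$. This contradicts (1.1) for large $N$, proving (1). By (1.1), atoms have mass less than $\eta$ for large $N$, and compactness gives (2).

Suppose a circle fixes $(b,u)$. It acts trivially on every component of positive $(u^*\omega+\lambda)$-mass, so these components map into its projectivized eigenspaces. Hence equality holds in (1.1) for each eigenspace. This reads
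$$a_0x+\omega(A')=(a_0+a)s/(N+1)$$
for some integral class $A'$ and some $0<s\le N$. If $N+1$ is a large prime, then $x\ne s/(N+1)$. We then only have to avoid countably many values of $a_0$.
\end{pf}

Let $\theta\in H_G^{2g}(B)$ be the $g$-th power of the pull-back, at the first marked point, of the equivariant hyperplane class.

\begin{lemma}
Let $J$ be fixed, and let $\eta$ be less than the area of every nonconstant $J$-sphere. Then
$$Z=\{(b,u):\overline\partial_Ju=0,\ m(b,u^*\omega)=0\}$$
is compact. For every class $\alpha$ on the moduli space of stable maps, $[Z](\theta\cup\alpha)=c\,[Z_1](\alpha)$, where $c\ne0$ is independent of $V$.
\end{lemma}

\begin{pf}
Lemma 1.1 keeps $b$ in $K$ and excludes bubbling, so $Z$ is compact. As in [HS], we compare the charts through doubly framed curves. Let $B_2$ be the smooth space of stable maps $(j,j_1)$ whose stabilized projections lie in $B$ and $B_1$. Let $Z_2$ be the locus $m=0$ in $Z_1\times_{B_1}B_2$.

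Along $Z_2$ the projection to $B$ contracts no component, since otherwise a nonconstant $J$-sphere would produce an atom of mass greater than $\eta$. So this projection is a submersion, and a thickening of $Z$ pulls back to one of $Z_2$. In its fibers, $\kappa_1$ cuts out one $G_1$-orbit transversally. Hence $[Z_2]=[Z]$.

Next let $T_1$ be a small thickening of $Z_1$. Put $T_2=T_1\times_{B_1}B_2$, and extend $m$ using $|u^*\omega|$. Where $m=0$, the projection to $B_1$ contracts no rational tail. Indeed, the rest of the curve would have degree less than $N+g$, and so would carry all the mass in a proper subspace. Thus only constant bridges are inserted at nodes, and $T_2$ is a thickening of $Z_2$.

The locus $m=0$ is proper over $T_1$ by Lemma 1.1. On a smooth curve $C$, every complete linear system of degree $N+g$ has a balanced position, unique modulo $G$ and nondegenerate ([BLY], [Do]). So the fiber modulo $G$ is ${\rm Pic}^{N+g}(C)$. The direct image of the Poincar\'e bundle, normalized at $x_1$, has $c_1=-\Theta$. Hence $\theta$ restricts to $(\Theta/(N+1))^g$, with integral $c=\pm g!/(N+1)^g$. Finally, the top compactly supported cohomology of $T_1/G_1$ is spanned by classes supported near points with smooth domain. The formula follows.
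\end{pf}

\section{Gromov--Witten invariants}

Let $(V,\omega)$ and $(V',\omega')$ be closed symplectic manifolds.

\begin{defn}
A homeomorphism $h:V\to V'$ is symplectic if every point has a neighborhood on which $h$ is a uniform limit of smooth symplectic embeddings (cf.\ [HLS], [CG]).
\end{defn}

By degree theory the inverses of these embeddings converge locally uniformly to $h^{-1}$ [BO].

Recall from [LT] that $\overline\F_A(V,g,k)$ consists of the isomorphism classes of continuous maps of class $A$ from $k$-marked nodal curves of genus $g$, such that every smooth rational component with zero rational homology class has at least three special points. It has the topology of uniform convergence along converging domains. Composition with $h$ is a homeomorphism onto $\overline\F_{h_*A}(V',g,k)$.

\begin{proposition}
If $h$ is symplectic, then $\omega(A)=\omega'(h_*A)$ and $c_1(V)(A)=c_1(V')(h_*A)$ for all $A\in H_2(V,\ZZ)$.
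\end{proposition}

Let $\F^0\subset\overline\F_{h_*A}(V',g,k)$ consist of the maps which are constant on every component of zero area. By Proposition 2.2 it receives the moduli spaces of both $V$ and $V'$. On these subspaces, forgetting a marked point and contracting is well defined and continuous.

\begin{proposition}
Assume $k\ge1$, $2g-2+k>0$ and $\omega(A)\ge0$. Let $Z,Z'$ be the spaces of Lemma 1.2 for $(V,A)$ and $(V',h_*A)$, with $\eta$ sufficiently small. Then
$$[Z](\theta\cup h^*\alpha)=[Z'](\theta\cup\alpha)\qquad\mbox{for all }\alpha\in H^*(\F^0).$$
\end{proposition}

These propositions are proved in sections 3 and 4. They give our main result.

\begin{theorem}
Let $h:V\to V'$ be a symplectic homeomorphism between closed symplectic manifolds. Then for all $g,k$ and $A\in H_2(V,\ZZ)$,
$$h_*\,e_A(V,g,k)=e_{h_*A}(V',g,k)$$
as rational homology classes of $\overline\F_{h_*A}(V',g,k)$. Consequently the homomorphisms $\rho^V_{A,g,k}(\beta)=e_A(V,g,k)\cap\pi_{g,k}^*\beta$ of {\rm[LT]}, where $\beta\in H^*(\M_{g,k})$ and $\pi_{g,k}$ stabilizes the domain, satisfy $h_*\rho^V_{A,g,k}=\rho^{V'}_{h_*A,g,k}$.
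\end{theorem}

\begin{pf}
We prove the equality in $\F^0$. Both moduli spaces are empty unless $\omega(A)>0$, or $A=0$ and $2g-2+k>0$. With $k+3$ marked points, the equality follows from Lemma 1.2 and Proposition 2.3.

The thickening with one more marked point is the universal curve over the original one [Hi]. So if $\omega(A)>0$, capping with the pull-back of $[\omega']$ at the last point and forgetting that point gives $\omega(A)$ times the class with one point fewer. This holds on both sides, by Proposition 2.2. If $A=0$, we use the cotangent class of the last point instead; the factor in passing from $l+1$ to $l$ points is $2g-2+l\ne0$. Three such steps finish the proof.
\end{pf}

The map $h$ preserves orientation and commutes with evaluation at marked points. Hence we have

\begin{theorem}
For all $\beta\in H^*(\M_{g,k})$ and $\alpha_i\in H^*(V')$, the Gromov--Witten invariants satisfy
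$$\Psi^V_{(A,g,k)}(\beta;h^*\alpha_1,\dots,h^*\alpha_k)=\Psi^{V'}_{(h_*A,g,k)}(\beta;\alpha_1,\dots,\alpha_k).$$
In particular, $h$ induces isomorphisms of the small and big quantum cohomology rings.
\end{theorem}

\section{The proof of Proposition 2.2}

In this section we define the local degree of $h$ along a map from a smooth curve and prove that it is $1$. Proposition 2.2 is obtained on the way. We begin with a compactness lemma for maps which solve an equation piecewise, with small jumps.

Let $O\subset\RR^{2l}$ be a ball about $0$ and $D\subset\CC$ a disc. Let $(J',\nu')$ be an equation for maps $D\to2O$, with $J'$ nearly constant. Suppose we have a sequence of the following objects, whose index we suppress:
\begin{itemize}
\item a continuous map $U$ from $D$ to the one-point compactification of $2O$;
\item a finite smooth partition of unity $\{\chi_i\}$ on $D$;
\item smooth maps $U_i$, defined on the part of $U^{-1}(2O)$ near ${\rm supp}\,\chi_i$, with $|U_i-U|\le\eps$.
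\end{itemize}
Here and below, $\Gamma$ is the set where no $\chi_i$ equals $1$. Where $\chi_i=1$ and $U\in O$, we assume that $U_i$ solves the equation, and we put $Q=dU_i$. Elsewhere we put $Q=0$. Finally we assume
\begin{equation}\tag{3.1}
\eps+|\Gamma|+\eps\sum_i\int_D|d\chi_i|+\sum_i\int_{\Gamma\cap U^{-1}(O)}\chi_i|dU_i|\longrightarrow0.
\end{equation}
The equation itself may vary in a smoothly convergent sequence.

\begin{lemma}
There is $\eta>0$, depending only on $O$ and on $C^1$-bounds for the equation, with the following property. Suppose that $|D|\le\eta$, $\int|Q|^2\le\eta$, and $U\in\frac14O$ on at least half of $D$. Then a subsequence converges in measure on $\frac12D$ to a smooth solution $U_\infty$ with values in $\frac12O$, and $Q\to dU_\infty$ weakly there. The convergence is uniform on most curves: for a smooth foliation by compact curves $c_s$, the function $s\mapsto\sup_{c_s}|U-U_\infty|$ tends to zero in measure.
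\end{lemma}

\begin{pf}
For $F\in C_c^\infty(O)$ put $H=\sum\chi_iF(U_i)$. Then $H-F(U)\to0$ uniformly. Since $\sum d\chi_i=0$,
$$dH=\sum\chi_i\,d(F(U_i))+\sum d\chi_i\,(F(U_i)-F(U)).$$
By (3.1), this is $dF(U)Q$ plus an error tending to zero in $L^1$. Apply compactness in $BV$ to countably many $F$. A subsequence of $U$ then converges almost everywhere to a map $U_\infty$ into $O\cup\{\infty\}$, and $Q$ converges weakly to some $Q_\infty$. We get $F(U_\infty)\in W^{1,2}$, with derivative $dF(U_\infty)Q_\infty$. The equation is affine in the derivative, so it holds almost everywhere on $U_\infty^{-1}(O)$.

Take $F\ge0$ equal to $1$ on $\frac14O$ and supported in $\frac13O$. Then $F(U_\infty)$ has mean at least $\frac12$ and Dirichlet integral $O(\eta)$. For small $\eta$ it is positive on the boundary of some concentric disc $D'\supset\frac12D$. Thus $U_\infty(\partial D')\subset\frac13O$.

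The graph of $U_\infty$ over $D'$ is an integer rectifiable current in $\CC\times\frac9{10}O$, of mass $O(\eta)$. Its boundary lies over $\partial D'$, because Stokes' theorem holds for $W^{1,2}$ maps of a surface. Its tangent planes are complex for the almost complex structure of the graph construction. Such a current has mass at least $c\,s^2$ in any small ball of radius $s$ which is centered on its support and misses its boundary (the monotonicity formula, see [PR]).

Hence for small $\eta$, the map $U_\infty$ almost everywhere avoids $\frac12O\setminus\frac25O$. A cutoff function across this shell then pulls back to a $W^{1,2}$ function with values in $\{0,1\}$, which must be constant. So $U_\infty\in\frac12O$ on $D'$. The Calder\'on--Zygmund inequality and bootstrapping show that it is smooth.

For the last statement we use Fubini's theorem. Outside a set of $s$ of arbitrarily small measure, the $L^2$-norm of $Q$ on $c_s$ is bounded, while the $L^1$-norms of the error and of $H-F(U_\infty)$ tend to zero. On a curve this implies uniform convergence.
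\end{pf}

Let $\Sigma$ be a closed Riemann surface. By a {\em fibration} we mean a submersion $X\to\Sigma$ with a closed $2$-form $\Omega$ which is nondegenerate on the fibers. The $\Omega$-orthogonal complement of the fibers is a connection. Let $Ds$ be the vertical derivative of a section $s$, and $R$ the horizontal part of $\Omega$. A solution of $(Ds)^{0,1}=\nu^{0,1}$, for a compatible fiberwise $J$, has energy measure
\begin{equation}\tag{3.2}
\tfrac12|Ds|_J^2\,dA=s^*\Omega-R(s)+|\nu^{0,1}|_J^2\,dA.
\end{equation}

An {\em approximation} $\fa$ consists of the following.
\begin{itemize}
\item A fibration $(X',\Omega')$, a section $s_0$ with a tubular neighborhood $\N$, and a finite open cover $\{\Sigma_i\}$ of $\Sigma$.
\item A sequence of fibrations $(X_n,\Omega_n)$ with smooth fiber-preserving maps $h_n:X_n\to X'$.
\item Fiber-preserving open embeddings $\Phi_i:X_n|_{\Sigma_i}\to X'$, called charts. Their images contain $\N|_{\Sigma_i}$, and $\Phi_i^*\Omega'=\Omega_n$, ${\rm dist}(\Phi_i,h_n)\le\eps_n\to0$.
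\end{itemize}
We use $h_n$ to say where in $X'$ a point of $X_n$ lies, and we shrink $\N$ and $X_n$ freely.

Sections $s$ of $X_n$ close to $s_0$ exist and are homotopic to each other, as one sees by patching in the charts. Put $\Delta=\int s^*\Omega_n-\int s_0^*\Omega'$, and let $\Delta_c$ be the corresponding difference of vertical Chern numbers. In our examples these are independent of large $n$. We call $\fa$ {\em neutral} if both vanish.

The basic example is $\fa(h,u')$, for a smooth map $u':\Sigma\to V'$. Here $X'=\Sigma\times V'$, the section $s_0$ is the graph of $u'$, and $X_n$ is a neighborhood of the graph of $h^{-1}u'$ in $\Sigma\times V$. The charts come from local approximations $\varphi_i$ of $h$.

A {\em model problem} is a system on $X'$ of the form
$$(Ds)^{0,1}_{J'}=(\nu'+w)^{0,1},\qquad\sigma(w,s):=\ell(w)+\int_\Sigma F(s)\,dA=0.$$
Here $w$ lies in a finite dimensional space $W$ of inhomogeneous terms, $\ell$ is linear, and $F$ is smooth, compactly supported and vector valued. We require that $(0,s_0)$ be a solution with invertible linearization $L$, and we orient the target of $\sigma$ so that it counts $+1$. Model problems exist: choose $W$ to span the cokernel, and then $\sigma$ to be an isomorphism on the kernel.

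A {\em transplant} of a model problem is a sequence of equations $(J_n,\nu_n(w))$ on $X_n$, together with the constraint $\sigma(w,h_ns)=0$. We require partitions of unity $\{\chi_i\}$ subordinate to $\{\Sigma_i\}$ and depending on $n$, and fixed neighborhoods $\N_0\subset\N_1\Subset\N_2\Subset\N$ of $s_0$, with the following properties.

\smallskip
\noindent(T1) On the part of $\N_0$ where $\chi_i=1$, the equation is the pull-back of the model equation by $\Phi_i$.

\noindent(T2) We have $\eps_n\sum\int|d\chi_i|\to0$. There are functions $C_n(z)\ge1$ which bound, in the metric of $J_n$ over $z$, both $\nu_n$ and the fiber derivatives on $\N_0$ of those $\Phi_i$ with $\chi_i(z)\ne0$. They are uniformly bounded off $\Gamma$, and $\int_\Gamma C_n^2\to0$.

\noindent(T3) There is $\hbar>0$ with the following property. Suppose a section over a disc of radius less than $\hbar$ has boundary in $\N_1$, and that its part outside $\N_1$ solves the equation and has energy less than $\hbar$. Then it stays in $\N_2$.
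\smallskip

Here is a standard construction. Take for $\chi_i$ smoothings of the indicator functions of a piecewise smooth partition. On $\N_1$, let $J_n$ be the compatible structure associated by polar decomposition with the average, with weights $\chi_i$, of the metrics of $\Phi_i^*J'$. Let $\nu_n=\sum\chi_i\Phi_i^*(\beta(\nu'+w))$, where $\beta=1$ near $\overline\N_0$ and $\beta$ has compact support in $\N_1$. Making $\Gamma$ thin enough gives (T2).

Next choose disjoint shells around $s_0$ between $\N_1$ and $\N_2$, one for each $i$. Over a slight shrinking of $\Sigma_i$, put $J_n=\Phi_i^*J'$ on the $i$-th shell, and extend $J_n$ arbitrarily. In the chart $\Phi_i$ the equation on this shell does not depend on $n$, so monotonicity gives (T3).

\begin{lemma}
Suppose $\Delta=0$, and fix a transplant. Choose successively $\eta,r,\gamma$ sufficiently small. Consider the solutions $(w,s)$ with energy at most $\eta$ on all discs of radius $r$, and with $|w|+\|{\rm dist}(h_ns,s_0)\|_{L^1}\le\gamma$. As $n\to\infty$ they converge in measure to $(0,s_0)$, and their energy measures converge to that of $s_0$. For large $n$ they lie in $\N_2$ and form a compact open set of solutions.
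\end{lemma}

\begin{pf}
By (T1), (T2) and the Cauchy--Schwarz inequality, Lemma 3.1 applies on small discs with $U_i=\Phi_is$. So a subsequence converges in measure to a solution of the model problem. This solution has small local energy and is $L^1$-close to $(0,s_0)$, hence $C^\infty$-close. Since $L$ is invertible, it equals $(0,s_0)$.

The last two terms of (3.2) converge in $L^1$, by bounded convergence and (T2). Since $\Delta=0$, the total energy converges. Energy is lower semicontinuous on open sets by Lemma 3.1, so the energy measures converge.

We can cover $\Sigma$ by small discs on whose boundaries $s$ is uniformly close to $s_0$. Then (T3) confines $s$ to $\N_2$. All the defining inequalities are now strict. There is no bubbling, since the fibers of $\N_2$ lie in balls. This gives openness and compactness.
\end{pf}

The expected dimension of this set is $2\Delta_c$. For neutral $\fa$, let $d(\fa)$ be its signed count. This is a sequence of integers defined for large $n$, and statements about it are meant for large $n$.

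Everything above applies, with uniform estimates, to smooth families over a compact parameter manifold. In a family we allow $W$ and the target of $\sigma$ to be vector bundles.

\begin{lemma}
The count $d(\fa)$ is independent of the model problem and of the transplant. It is constant in families and multiplicative under fiber products. It equals $1$ if all the charts agree.
\end{lemma}

\begin{pf}
By Lemma 3.2, a path of choices gives a compact cobordism. Replacing $W$ by $W\oplus W'$ and $\sigma$ by $(\sigma,w')$ changes no solutions. After such stabilizations, any two model problems are joined by a path: take $W$ large enough along a path of equations, and extend $\sigma$ as an isomorphism on the kernel bundle.

Now take two transplants of one model problem. Modify each inside its $\N_0$, first cutting off $\nu_n$ and then inserting the same standard shells, very close to $s_0$. Throughout this modification (T3) is unaffected, and (T1), (T2) hold on a smaller neighborhood. The counted solutions now stay inside the new shells, so we may discard what lies outside.

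Let $\zeta$ be a Morse function on $\Sigma$. Use the first transplant on $\{\zeta>t\}$ and the second on $\{\zeta<t\}$, interpolating in a very thin strip. The level sets have bounded length, so this is a path of transplants.

A product of transplants is a transplant, since (T3) can be checked factor by factor. If the charts agree, the model problem is its own transplant.
\end{pf}

\begin{proposition}
For every smooth $u':\Sigma\to V'$, the approximation $\fa(h,u')$ is neutral and $d(\fa(h,u'))=1$.
\end{proposition}

\begin{pf}
{\em Step 1: $\fa=\fa(h,u')$ is neutral and $d(\fa)=\pm1$.}
Let $u$ be a smooth map very close to $h^{-1}u'$, and put $\fb=\fa(h^{-1},u)$. The diagonal is a symplectic submanifold of $(V'\times V',\omega'\oplus\omega')$, and the exchange of factors acts by $-1$ on its normal bundle. By the equivariant neighborhood theorem, there is a symplectic isotopy $R_t$ near the diagonal, fixing it, from the identity to the exchange. The charts
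$$(1\times\varphi_i^{-1})\circ R_t\circ(\varphi_i\times1)$$
define a family of approximations which starts at $\fa\times\fb$. At its end every chart is $(x,y)\mapsto(y,x)$. Therefore $\fa\times\fb$ is neutral and $d(\fa\times\fb)=1$.

In particular, a product transplant has solutions converging as in Lemma 3.2. Applying (3.2) and lower semicontinuity to each factor gives $\Delta(\fa)\ge0$ and $\Delta(\fb)\ge0$. Their sum is zero, so both vanish. Lemma 3.2 now applies to each factor. Their expected dimensions are opposite. If one were negative, a perturbation would make that factor empty, and the count for the product would be zero. So both factors are neutral, and $d(\fa)d(\fb)=1$.

\smallskip
{\em Step 2: reduction to the sphere.}
Take a holomorphic branched cover $\pi:\Sigma\to S^2$, unbranched over $\infty$. Let $D$ be a union of small disjoint discs about $\infty$ and the branch values. After a homotopy, $u'$ is constant near $\pi^{-1}(\overline D)$. There we use a single chart and Darboux coordinates, so that both fibrations are products with a ball in $\CC^l$. We choose a model problem and a transplant which are the standard equation $\overline\partial s=0$ there. By unique continuation, $W$ and $F$ can be supported elsewhere.

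Away from the branch values, form the product of the fibers over the sheets of $\pi$. Near a branch value, extend it as the holomorphic bundle $\pi_*\OO^l$. Give this bundle a Hermitian metric equal to the given flat one outside a smaller disc, and the form $\frac i2\partial\overline\partial|v|^2$. The connection of this form is the Chern connection. We obtain a neutral approximation $\pi_*\fa$ over $S^2$, with a model problem and a transplant. Over $D$, condition (T3) follows from monotonicity.

Holomorphic sections of $\pi_*\OO^l$ over $D$ are the same as holomorphic maps $\pi^{-1}(D)\to\CC^l$. The counted solutions, upstairs and downstairs, tend to zero locally uniformly over $D$, so they correspond to each other. The kernels and cokernels of the linearizations also correspond, along the whole path to their complex linear parts. So the signs agree, and $d(\pi_*\fa)=d(\fa)$.

From now on $\fa$ denotes a neutral approximation over $S^2$ which near $\infty$ is a product with a ball in some $\CC^l$, with a single chart. We must show that $d(\fa)\ne-1$.

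\smallskip
{\em Step 3: a secondary invariant.}
By a {\em tangential framing} we mean a symplectic isomorphism, near $s_0$, from the vertical tangent bundle of $X_n$ to the pull-back of $s_0^*T^vX'$. Since $\Delta_c=0$, our $\fa$ has one which is standard near $\infty$. It induces tangential framings on all the families built from $\fa$ below.

Consider a family over $S^1$ of neutral approximations with tangential framing. After a generic perturbation, the counted solutions form a closed $1$-manifold $M$. Stably, $TM$ is the sum of $TS^1$ and the index bundle of the linearizations.

Through the tangential framing, each linearization is a real Cauchy--Riemann operator on $s_0^*T^vX'$, for some compatible complex structure, with finite rank terms added. These operators form a contractible space which contains the invertible operator $L$. So the index bundle is canonically trivialized. Give $S^1$ its bounding framing. Then $M$ has a class
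$$I\in\Omega_1^{\rm fr}=\ZZ/2.$$
The cobordisms of Lemma 3.3 are framed in the same way. So $I$ is independent of choices and invariant under deformations of the family. It vanishes for a constant family.

\smallskip
{\em Step 4: the exchange family.}
Let $I_0$ be the invariant of the mapping torus of the exchange of factors on $\fa\times\fa$. We compute it twice.

First perturb the problem for $\fa$ so that it has $p$ positive and $q$ negative regular solutions, and use its square. Each unordered pair of distinct solutions gives a circle which doubly covers $S^1$. Its framing is the pull-back of the bounding one, which does not bound, so it contributes $1$.

A diagonal pair gives a circle covering $S^1$ once. Its linearization is that of one solution, tensored with $\RR\oplus\Lambda$, where $\Lambda$ is the M\"obius bundle. For a positive solution, the path of operators to $L$ is homotopic to a path of invertible ones, and the contribution is $0$. For a negative solution, the framing is changed by the automorphism $-1$ of $\RR\oplus\Lambda$. On $\Lambda$ this is stably the loop of reflections in a line turning through the angle $\pi$, which generates $\pi_1(O)$. So the contribution is $1$. Thus
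$$I_0=\binom{p+q}2+q\pmod2.$$
If $p-q=-1$, this equals $1$.

We now show that $I_0=0$. For a smooth map $f:S^2\to S^2$ fixing $\infty$, call the closure of $f^{-1}(\CC)$ its support. Let $c\in S^3\subset\CC^2$. Off the support, $f^*\fa\times(\CC^l\otimes c^\perp)$ is identified with the trivial approximation with fiber $\CC^l\otimes\CC^2$, by $(x,y)\mapsto x\otimes c+y$.

We define an approximation $\fa(f_1,c_1;f_2,c_2)$ in two cases. If the supports are disjoint, we glue by these identifications. If $c_1\perp c_2$, we take $f_1^*\fa\times f_2^*\fa$. The definitions agree when both apply, and they are symmetric in the two pairs.

Fix $f$ of degree one, supported in the unit disc. Take a path of orthonormal frames $(c_1(t),c_2(t))$, $0\le t\le1$, from $(e_1,e_2)$ to $(e_2,e_1)$. For $0\le s\le2$,
$$t\longmapsto\fa\big(f(\cdot-se^{i\pi t}),c_1(t);\ f(\cdot+se^{i\pi t}),c_2(t)\big)$$
closes up to a family over $S^1$. For $s=0$ it is the exchange family of $f^*\fa$, whose invariant is $I_0$.

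For $s=2$ the supports are disjoint, so $c_1,c_2$ need no longer be orthogonal. Together they form a loop in $S^3$, which we contract to $e_1$. Up to a trivial factor, the family is now the pull-back of $\fa$ by a loop of based maps $S^2\to S^2$ of degree two.

The fundamental group of the space of such maps is $\pi_3(S^2)=\ZZ$. By the Pontryagin construction, it is generated by turning one of the two supporting discs once about its center. So we may deform the loop to one in which the first disc turns some number $v$ of times and the second stays fixed. Move $c_2$ to $e_2$, and then slide both discs to the origin. We arrive at the product of the family $t\mapsto f(e^{2\pi ivt}\,\cdot)^*\fa$ with the constant family $f^*\fa$.

Rotation of $S^2$ is holomorphic. It identifies the first factor with a constant family, together with its model problem, transplant and tangential framing. So the solution manifold of the first factor bounds. That of the product consists of finitely many copies of it. Hence $I_0=0$, and $d(\fa)\ne-1$.
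\end{pf}

Every class in $H_2(V',\ZZ)$ is represented by a map $u'$ from a closed surface. So neutrality proves Proposition 2.2.

\section{The proof of Proposition 2.3}

Fix compatible structures $J,J'$ on $V,V'$, and embed $V'$ in a Euclidean space $E$. For a map $u$ into $V$ we write $U=h\circ u$.

Choose $\delta>0$ so small that nearest point projection to $V'$ is defined on its $100\delta$-neighborhood. We also require every ball of radius $20\delta$ in $V'$ to be a nearly Euclidean coordinate ball, on which $J'$ is nearly constant and over which $h$ is a limit of symplectic embeddings. Put $\gamma=\delta/100$.

By monotonicity there is $\hbar>0$ such that a nonconstant $J$-curve through $x$, proper in $h^{-1}B(hx,\delta/2)$, has area at least $\hbar$. We also take $\hbar$ below the area of every nonconstant $J'$-sphere.

Two increasing functions $\vartheta,\vartheta_1$, tending to $0$ at $0$, will appear below. They depend only on $h,\delta,J,J'$, and in particular not on $B$. Choose $\eta<\hbar$ so small that $\vartheta(\eta),\vartheta_1(\eta)\le\gamma/4$, and that Lemma 3.1 and the small energy estimates apply to maps of energy at most $\eta$.

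Now take $B$ and $K$ from Lemma 1.1, and a compact invariant neighborhood $K_1$ of $K$. Choose a space $W$ which thickens $Z'$. Scale its norm so that $|w|\le1$ implies a $C^1$-bound by $1$ in local conformal coordinates. We only consider $b\in K_1$ and $|w|\le1$.

\medskip\noindent{\bf Functions on the domain.}
Give $\C$ an invariant Hermitian metric for which the two branches at each node are orthogonal to each other and to the nodal locus. Let $q$ be a smooth invariant function, positive off the nodal locus and equal to the squared distance near it.

Let $\rho>0$ be small. After rescaling by $\rho^{-1/2}$, the fibers near the nodes approach the curves $xy={\rm const}$ in $\CC^2$, and $q/\rho$ approaches $|x|^2+|y|^2$. Put $r_2=c\sqrt\rho$, where $c$ is a small absolute constant. For $q(z)\ge\rho/2$ and $r\le r_2$, the fiberwise discs $D(z,r)$ are nearly Euclidean and lie in $\{q>\rho/4\}$.

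There is an invariant function $\zeta$, with values in $[\frac14,\frac34]$, whose first and second derivatives along the fibers do not vanish simultaneously on $\{q\ge\rho/4\}$. To see this, give $\OO(x_1)$ a metric with positive fiberwise curvature on that set. On one fiber this is possible, because the set is either a whole smooth fiber or omits an open part of every component. The condition is open and convex, so we can patch over $B$ and average over $G$. Let $\zeta$ be an affine function of the squared norm of the canonical section. The logarithm of this norm has nonzero Laplacian, and the zero at $x_1$ is nondegenerate.

Near any point, a function with this property is strictly monotone, convex or concave along all lines in each of two directions at an angle of at least $\pi/8$. Let $S$ be a smooth nondecreasing function which is $0$ on $(-\infty,0]$ and $1$ on $[\eps',\infty)$. Integrating along these lines, we find $r_1\le r_2$ and an {\em absolute} constant $C$ such that
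\begin{equation}\tag{4.1}
\int_{D(z,r)}\big|d\big(S(t-\zeta)S(q-\rho)\big)\big|\le Cr
\end{equation}
for $q(z)\ge\rho/2$, all $\eps'<\frac14$, and all $(t,r)$ on the path
$$([0,1]\times\{r_1\})\cup(\{1\}\times[r_1,r_2]).$$
On the second leg $S(t-\zeta)=1$, and we use the model for $q$. We also take $r_1$ so small that $U$ has oscillation less than $\gamma/4$ on discs of radius $r_1$, for all $(b,u)\in Z$.

There are a finite dimensional representation $\Xi$ of smooth functions $\C\to E$ and equivariant linear maps $P_r:L^1(\C_b,E)\to\Xi$, continuous in $(b,r)$, with the following property. If $U$ takes values in $V'$ and $q(z)\ge\rho/2$, then $P_rU(z)$ is within $\gamma/10$ of the mean of $U$ on $D(z,r)$. Indeed, approximate the averaging kernel in $L^1$ by a continuous invariant kernel, and apply the Stone--Weierstrass and Peter--Weyl theorems. We let $\xi$ range over a compact ball of $\Xi$ containing all such $P_rU$ in its interior.

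\medskip\noindent{\bf The equations.}
Choose finitely many $y_i\in V'$, $i\ge1$, and smooth functions $p_i\ge0$ on $E$ supported in $B(y_i,\delta)$. We require $\sum p_i\le1$, with equality within $\delta/4$ of $V'$. Put $A_i=p_1+\dots+p_i$ and $A_0=0$. Choose $\Lambda$ so large that all the functions $\Lambda\zeta-A_i\circ\xi$ have the nonvanishing property of $\zeta$.

Let $\hat S$ agree with $S$ on $[0,1]$ and satisfy $\hat S(x+1)=\hat S(x)+1$. Define
\begin{gather*}
\chi_i=S(t-\zeta)S(q-\rho)\big[\hat S(\Lambda\zeta-A_{i-1}\circ\xi)-\hat S(\Lambda\zeta-A_i\circ\xi)\big]\quad(i\ge1),\\
\chi_0=1-\sum_{i\ge1}\chi_i.
\end{gather*}
This is a partition of unity, and for $i\ge1$ the function $\chi_i$ vanishes where $p_i(\xi)=0$. For fixed $\rho$, the fiberwise integrals $\int|d\chi_i|$ are bounded independently of $\eps'$, and $|\Gamma|\to0$ uniformly as $\eps'\to0$.

Let $\varphi_i$ be a symplectic embedding of $h^{-1}B(y_i,20\delta)$ within $\eps$ of $h$. Choose a compatible structure $J_i$ on $V$ which equals $\varphi_i^*J'$ on $h^{-1}B(y_i,3\delta)$ and equals $J_0:=J$ outside $h^{-1}B(y_i,4\delta)$. Let $\beta_i$ be a cutoff function equal to $1$ on $B(y_i,2.6\delta)$ and supported in $B(y_i,2.9\delta)$.

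Our equation over $B\times W\times\Xi$ uses the compatible structure associated with the average, with weights $\chi_i$, of the metrics of the $J_i$. Its inhomogeneous term is $\sum_{i\ge1}\chi_i\varphi_i^*(\beta_iw)$. It has two properties.

\smallskip
\noindent(P1) Where $\chi_i=1$, $i\ge1$, and $|hx-\xi(z)|<3\delta/2$, it is the pull-back of $(J',w)$ by $\varphi_i$.

\noindent(P2) Where $\chi_0=1$, or $|hx-\xi(z)|>5\delta$, it is $(J,0)$.
\smallskip

By (P2), a bubble of area less than $\hbar$ lies in a contractible set and is constant. So solutions with local energy at most $\eta$ do not bubble.

We choose $\eps$ after $\rho$, and $\eps'$ after $\eps$. For fixed $\eps$ the almost complex structures lie in a compact set independent of $\eps'$. So we can take $\eps'$ so small that all the error integrals over $\Gamma$ below tend to zero with $\eps$.

The parameter $\xi$ selects the chart, and it must stay close to $U$. We measure this by
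$$\mathrm{dev}(\xi,u)=\max_{q(z)\ge\rho/2}\ \frac1{|D(z,r)|}\int_{D(z,r)}|U-\xi(z)|.$$
This function is continuous, because $q$ has no fiberwise local maximum near the nodes.

\begin{lemma}
Fix $\rho$. Suppose a solution has $\mathrm{dev}\le\gamma$, and energy at most $e\le\eta$ on $D=D(z,r)$, where $q(z)\ge\rho/2$. Then the mean oscillation of $U$ on $D$ is at most $\vartheta(e)+o(1)$ as $\eps\to0$, uniformly along the path of $(t,r)$.
\end{lemma}

\begin{pf}
Put $y=\xi(z)$. If $z'\in D$ and $q(z')\ge\rho$, the discs about $z$ and $z'$ overlap in more than a third of each. Hence $|\xi(z')-y|\le6\gamma$, and $\xi(z')$ is within $\gamma$ of $V'$. So (P1) applies over $D$ on $h^{-1}B(y,1.1\delta)$. Also $1-\chi_0=S(t-\zeta)S(q-\rho)$ on $D$.

Let $F(x)=\beta(x)(x-y,1)$, where $\beta$ is a cutoff function equal to $1$ on $B(y,\delta/2)$ and supported in $B(y,\delta)$. For $\tau>0$, take a smooth map $h_\tau:V\to E$ within $\tau$ of $h$, with Lipschitz constant $L(\tau)\ge1$. Put
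$$H=\chi_0F(h_\tau u)+\sum_{i\ge1}\chi_iF(\varphi_iu).$$
Then $|H-F(U)|\le C(\tau+\eps)$. Differentiate as in Lemma 3.1, and use (P1), (P2) and (4.1). We get
$$\int_D|dH|\le CrL(\tau)\sqrt e+Cr\tau+C\eps\sum_{i\ge1}\int_D|d\chi_i|+o(1).$$
By the Poincar\'e inequality, $F(U)$ has mean distance at most $\vartheta_0=C(\tau+L(\tau)\sqrt e)+o(1)$ from a constant.

Since $\mathrm{dev}\le\gamma$, we have $\beta(U)=1$ on more than half of $D$. The last component of $F$ then shows that $1-\beta(U)$ has mean at most $3\vartheta_0$. As $U$ is bounded, the first component shows that its mean oscillation is at most $C\vartheta_0$. We take $\vartheta(e)=C\inf_\tau(\tau+L(\tau)\sqrt e)$.
\end{pf}

Let $\Y(\rho,\eps)$ be the set of solutions $(b,w,\xi,u)$ with $(t,r)=(1,r_2)$, $\xi=P_rU$, $\mathrm{dev}\le\gamma$, and energy at most $\eta$ on all open balls of radius $r_0$. It is compact. By Lemma 4.1, for small $\eps$ we have $\mathrm{dev}\le\gamma/2$ on it. Let $Z(\rho,\eps)\subset\Y(\rho,\eps)$ be the zero set of
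$$s=(w,m(b,u^*\omega)).$$

\begin{lemma}
For small $\rho$, and then small $\eps$, the classes $[Z]$ and $[Z(\rho,\eps)]$ take the same value on $\theta\cup h^*\alpha$.
\end{lemma}

\begin{pf}
Along the path of $(t,r)$, consider the solutions with $s=0$, $\xi=P_rU$ and $\mathrm{dev}\le\gamma$. Their energy measure is $u^*\omega$, which is balanced. By Lemma 1.1 they have $b\in K$, local energy less than $\eta$, and finite stabilizers. So they form a compact set. By Lemma 4.1 they have $\mathrm{dev}\le\gamma/2$, so this set is also open among the solutions of $s=0$, $\xi=P_rU$. It maps continuously to $\F^0$, since solutions are constant on components of zero area.

At $t=0$ the equation is $(J,0)$. By the choice of $r_1$, the set is there the whole graph of $P_rU$ over $Z$, which has the same class as $Z$. Now apply (E2).
\end{pf}

Let $\Y'$ be the set of solutions $(b,w,u')$ of $(J',w)$ in the class $h_*A$, with energy at most $\eta$ on all open balls of radius $r_0$. It is compact.

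\begin{lemma}
Let $\rho_n\to0$, and let $\eps_n\to0$ sufficiently fast. Every sequence $(b_n,w_n,\xi_n,u_n)\in\Y(\rho_n,\eps_n)$ has a subsequence converging to some $(b,w,u')\in\Y'$ in the following sense:

\noindent(1) $b_n\to b$, $w_n\to w$, and $U_n\to u'$ in measure;

\noindent(2) $\limsup|U_n(z_n)-u'(z)|\le8\delta$ whenever $z_n\to z$;

\noindent(3) the energy measures converge weakly, and $u_n^*\omega\to u'^*\omega'$ weakly.
\end{lemma}

\begin{pf}
First fix $\rho$ and let $\eps\to0$. By (P1) and $\mathrm{dev}\le\gamma$, Lemma 3.1 applies on each disc $D(z,r_2)$ with $q(z)\ge4\rho$. So the maps $U$ subconverge in measure on $\{q\ge4\rho\}$ to solutions of the equation in $V'$.

Therefore, if $\eps_n$ is small enough, there are solutions $u_n'$ in $V'$ on $\{q\ge4\rho_n\}$, with parameters within $1/n$ of $(b_n,w_n)$, which have two properties. Their means on the discs of radius $r_2$ centered in $\{q\ge8\rho_n\}$ are within $1/n$ of those of $U_n$. Their energy measures are bounded by those of $u_n$, up to an error tending weakly to zero. By the small energy estimates, a subsequence converges smoothly off the nodes to a solution $u'$. It extends over the normalization of $\C_b$, but may a priori jump at a node.

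Fix a node and a small $\rho_0$. Let $e\le\eta$ be the upper limit of the energy of $u_n$ on the part of $\{q\le\rho_0\}$ near that node. We claim that the means of $U_n$ on the discs centered in $\{\rho_n/2\le q\le\rho_0/2\}$ differ from each other by at most
\begin{equation}\tag{4.2}
\vartheta_1(e)+o(1).
\end{equation}
There are three overlapping regions to consider.
\begin{itemize}
\item On each component of $\{8\rho_n\le q\le\rho_0/2\}$, the cylinder estimate for $u_n'$ bounds the variation by $C\sqrt e+o(1)$.
\item On $\{q\le\rho_n\}$ the map $u_n$ is $J$-holomorphic. So it has oscillation at most $C\sqrt e$ on $\{q\le3\rho_n/4\}$, and we apply the modulus of continuity of $h$.
\item On $\{\rho_n/2\le q\le16\rho_n\}$ we apply Lemma 4.1 along chains of overlapping discs. By the model at the node, the length of these chains is bounded by an absolute constant.
\end{itemize}
This proves (4.2) and defines $\vartheta_1$.

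It follows that the jumps of $u'$ are at most $\gamma/4$, and that $\xi_n$ is within $4\gamma$ of $u'$ on $\{q\ge\rho_n/2\}$ for large $n$. We may assume that $\eps_n$ decreases fast enough for (3.1). Then Lemma 3.1 applies to $U_n$ itself on fixed small discs away from the nodes. So $U_n\to u'$ in measure, and uniformly on most curves.

Cover $\C_{b_n}$ by small discs and necks, each of energy at most $\eta$, on each of which $u'$ is within $\delta/2$ of a point $y$. Choose their boundary circles so that $U_n$ is within $\delta$ of $y$ on them. By (P2), $u_n$ is $J$-holomorphic where $|U_n-y|>6\delta$. Since $\eta<\hbar$, it cannot reach $|U_n-y|=7\delta$. This proves (2).

Close the jumps of $u'$ by short arcs. By (2) the resulting map is homotopic to $U_n$, so $u'$ has total class $h_*A$. By Proposition 2.2, $\int u_n^*\omega=\int u'^*\omega'$. As in Lemma 3.2, the identity (3.2) and lower semicontinuity now give (3). In particular $e\to0$ as $\rho_0\to0$. By (4.2), $u'$ has no jumps.
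\end{pf}

\begin{lemma}
Let $(b,w_0,u')$ be a point with smooth domain in a small thickening of $Z'$. Choose $\sigma$ making it the solution of a model problem on $\C_b$. Consider the points of $\Y(\rho,\eps)$ over $b$ with $\sigma(w-w_0,U)=0$ which lie in a fixed small $L^1$-neighborhood of $(w_0,u')$. For small $\rho$, and then small $\eps$, their count is $1$.
\end{lemma}

\begin{pf}
Fix $\rho$ so small that $q>4\rho$ on $\C_b$, and that $u'$ has oscillation less than $\gamma/4$ on discs of radius $r_2$. Deform the constraint on $\xi$ through
$$\xi=(1-\tau)P_{r_2}U+\tau P_{r_2}u',\qquad0\le\tau\le1,$$
keeping all the inequalities. As $\eps\to0$, Lemma 3.1 and the nondegeneracy of $u'$ show that the solutions converge in measure to $(w_0,u')$. Their energy measures converge by (3.2) and Proposition 2.2. So all the inequalities are strict, and the count is independent of $\tau$. For the same reason we may replace $h$ in $\sigma$ by a smooth approximation.

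At $\tau=1$ we have a transplant for $\fa(h,u')$: (P1) gives (T1), the choice of $\eps'$ gives (T2), and (P2) gives (T3). Our solutions are exactly those of Lemma 3.2, since for fixed $\rho$ convergence in measure implies $\mathrm{dev}<\gamma$. The count is $1$ by Proposition 3.4.
\end{pf}

\begin{pf}[Proof of Proposition 2.3]
Choose a countable dense set of points with smooth domain in a small thickening of $Z'$. Take $\rho_n\to0$. Take $\eps_n$ so small that Lemmas 4.2 and 4.3 hold, and that Lemma 4.4 holds at each of these points for all large $n$. Write $\Y_n=\Y(\rho_n,\eps_n)$ and $Z_{(n)}=Z(\rho_n,\eps_n)$.

By Lemma 4.3, $\Y=\Y'\sqcup\bigsqcup_n\Y_n$ is a compact metrizable $G$-space, in which each $\Y_n$ is open and closed, and $s$ is continuous on it. Its zero set is $Z'\sqcup\bigsqcup_nZ_{(n)}$. We freely discard finitely many $n$.

We first extend $\alpha$ over this zero set. In the family of curves over $s^{-1}(0)$, collapse each connected subcurve of zero energy. By Lemma 4.3(3), a limit of such subcurves is again one, so the quotient is compact Hausdorff. The evaluation map over $Z'$ descends to it. By the Tietze theorem, averaging and projection, it extends to an invariant map $v$ into $V'$, defined over $Z_{(n)}$ for large $n$.

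By Lemma 4.3(2), $|v-U|\le9\delta$ there. The segment from $U$ to $v$ projects to a homotopy through maps which are constant on the collapsed subcurves. Hence $v$ defines a continuous map $s^{-1}(0)/G\to\F^0$. It is the natural map on $Z'/G$, and it is homotopic to $u\mapsto h\circ u$ on $Z_{(n)}/G$. Pull back $\alpha$ by this map and extend it to a neighborhood.

Take a small invariant open neighborhood $\U$ of $s^{-1}(0)$ in $\Y$. We may assume that the stabilizers are finite on $\U$, that all the defining inequalities are strict, and that $T'=\U\cap\Y'$ is a thickening of $Z'$. Then $\U_n=\U\cap\Y_n$ is an open set of solutions of $\xi=P_{r_2}U$, and so has a class $[\U_n]$. By Proposition 2.2 its dimension is that of $T'/G$. Put
$$\beta=\theta\cup\alpha\cup s^*\Th\in H_c^*(\U/G).$$
By (E1) and Lemma 4.2, it suffices to show that $[\U_n](\beta)=\langle\beta,[T'/G]\rangle$ for large $n$. We may assume that $\beta$ has top degree.

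The restriction of $\beta$ to $T'/G$ is a finite linear combination of the classes of points $(b,w_0,u')$ from our dense set. Each such class is the Thom class of two local equations: the first fixes $b$ in a slice for the $G$-action, and the second is $\sigma=0$. We sum it over the finite stabilizer of $b$. These equations are continuous near the point in $\U$, so they extend its class to $H_c^*(\U/G)$. By (E1), (E3) and Lemma 4.4, the extended class has value $1$ on $[\U_n]$ for large $n$, as it does on $[T'/G]$.

The difference between $\beta$ and this combination of extended classes restricts to zero on $T'/G$. By the continuity of \v Cech cohomology, it restricts to zero on $\U_n/G$ for large $n$. This proves Proposition 2.3.
\end{pf}

\section{An example in dimension four}

Theorem 2.4 carries information even when there are no rational curves. Let $h:V\to V'$ be a symplectic homeomorphism of closed symplectic $4$-manifolds with $b_2^+>1$ and arbitrary fundamental group.

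Ionel and Parker [IP] express Taubes' invariant ${\rm Gr}$ by a universal formula in the Ruan--Tian invariants of all genera. In dimension four these agree with the invariants used here [Hi]. By Taubes [Ta], ${\rm Gr}(A)$ is, up to the choice of homology orientation, the Seiberg--Witten invariant of the ${\rm spin}^c$ structure ${\mathfrak s}_\omega+{\rm PD}(A)$. Here ${\mathfrak s}_\omega$ is the canonical ${\rm spin}^c$ structure. So Theorem 2.5 gives
$$SW_V({\mathfrak s}_\omega+{\rm PD}(A))=\pm SW_{V'}({\mathfrak s}_{\omega'}+{\rm PD}(h_*A))\qquad\mbox{for all }A.$$

For instance, let $X_K$ be obtained from a $K3$ surface by surgery along a fibered knot $K$ [FS]. It is symplectic and homeomorphic to $K3$, and its Seiberg--Witten invariant is the Alexander polynomial of $K$. For the trefoil and the figure eight knot, the two manifolds therefore admit no symplectic homeomorphism. Their genus zero invariants vanish in every nonzero class, and the obstruction comes from holomorphic tori.

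\end{document}
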